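\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Ic}{\mathcal I}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Hc}{\mathcal H}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}

\title[The nonlocal Plateau problem]{On the Plateau Problem for the Nonlocal Area of Surfaces with Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Paroni, Podio-Guidugli and Seguin defined a nonlocal area of order $s\in(0,1)$ for surfaces with boundary. We solve the Plateau problem for this area and study its solutions at the boundary. If $s$ exceeds a universal constant less than $1$, every $C^2$ link in $\R^3$ bounds a minimizing embedded surface that is regular up to the boundary. For small $s$ this is false: there are six round circles whose only minimizer has five sheets meeting along one of them.
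\end{abstract}

\maketitle

\section{Introduction}

A soap film is held in place by a wire. The standard theory of nonlocal minimal surfaces has no place for a wire: its surfaces bound sets, and the whole set must be prescribed outside a container. The nonlocal area of \cite{PPS} makes sense for surfaces with boundary, orientable or not. It is therefore natural to ask whether every wire spans a surface of least nonlocal area, and whether that surface meets the wire as a classical one does. We first recall some background.

For $0<s<1$ and disjoint sets $A,B\subset\R^n$, put
\[
K(\xi):=|\xi|^{-n-s},\qquad \Ic(A,B):=\int_A\int_BK(x-y)\,dxdy .
\]
The $s$-perimeter of a bounded set $E$ is $\Ic(E,\Cc E)$, where $\Cc E$ is the complement of $E$. The study of its local minimizers began with Caffarelli, Roquejoffre and Savin \cite{CRS}. Minimizers are smooth for $n=2$ \cite{SV}, for $n=3$ \cite{Th}, and for $n\le7$ when $s$ is close to $1$ \cite{CV}; they can be singular for $n=7$ and small $s$ \cite{Pa}. They may also stick to the wall of the container rather than attain their data continuously \cite{DSV}.

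Almost every segment with exactly one end in $E$ crosses $\partial E$ an odd number of times. Starting from this, Paroni, Podio-Guidugli and Seguin \cite{PPS} defined the $s$-area of a compact hypersurface $\Sc$ relative to a bounded open set $\Omega$. Up to a constant factor, and with our $s$ in place of their $2s$, it is
\begin{equation}\label{area}
\Ac(\Sc,\Omega):=\frac12\iint_{\mathcal X(\Sc)}K(x-y)\max\{\chi_\Omega(x),\chi_\Omega(y)\}\,dxdy,
\end{equation}
where $\mathcal X(\Sc)$ is the set of pairs for which $[x,y]$ crosses $\Sc$ an odd number of times. They computed its limit as $s\to1$ and its first variation. Onoue \cite{On} studied the shape of smooth critical points spanning particular boundaries. To our knowledge, neither existence nor boundary regularity of minimizers with a general boundary has been established.

For the classical area, boundary regularity goes back to Allard \cite{Al} and Hardt and Simon \cite{HS}. In particular, unoriented surfaces of least area in $\R^3$ are regular at every boundary point; see \cite{GL}. That theory rests on the monotonicity formula. The monotonicity formula of \cite{CRS} uses an extension of $\chi_E$ to a half-space, and it does not apply at $\partial\Sc$, where there is no set $E$.

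Section 2 lists the known results we use. In Section 3 we give a weak formulation of the Plateau problem for \eqref{area} and solve it. In Section 4 we turn the first variation into an inequality between rays issuing from a point of the surface. This inequality replaces monotonicity in Section 5, where we prove an $\ve$-regularity theorem at the boundary, uniformly as $s\to1$. Sections 6 and 7 treat the two ends of the range of $s$.

In short, the outcome is as follows. For every compact $C^2$ boundary $\Gamma$ of codimension two in $\R^n$ and every $s$, a minimizer exists (Theorem~\ref{exist}). Moreover:
\begin{enumerate}
\item If $\Gamma$ lies on a uniformly convex hypersurface, all boundary points are regular, for every $n$ and $s$ (Corollary~\ref{extreme}).
\item There is $s_1<1$ such that, for $s>s_1$ and \emph{every} $\Gamma\subset\R^3$, each minimizer is an embedded $C^{1,\alpha}$ surface with boundary $\Gamma$. In $\R^n$ the singular part of $\Gamma$ has dimension at most $n-4+o(1)$ as $s\to1$ (Theorem~\ref{near1}).
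\item For every $n\ge2$ and all small $s$, there is a union of six round spheres whose unique minimizer is singular along an entire component (Theorem~\ref{five}).
\end{enumerate}
The third statement has no classical counterpart, since two of five sheets meeting along a wire could be detached from it with a saving of area. For small $s$, long segments dominate the energy and hold the sheets in place. The two thresholds are not explicit, and we do not decide what happens between them for general $\Gamma$.

\section{$s$-perimeter and regularity of surfaces without boundary}

Throughout, $n\ge2$, $B_r(x)$ is an open ball, $B_r=B_r(0)$, and $\alpha_{n-1}$ is the volume of the unit ball of $\R^{n-1}$. By $\partial E$ we mean the set of points near which $\chi_E$ is not a.e.\ constant. We call $E$ \emph{$\Lambda$-minimal in $B_1$} if replacing $E$ by $E\triangle D$, with $D\subset B_1$, lowers its $s$-perimeter relative to $B_1$ by at most $\Lambda|D|$.

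\smallskip
\noindent\textbf{(F1) Flatness} \cite{CG,F2M3,DSVV}. There are $\ve_0,\gamma,C>0$, depending on $n,s,\Lambda$, with this property. If $E$ is $\Lambda$-minimal in $B_1$, $0\in\partial E$, and $\partial E\cap B_1$ lies within $\ve_0$ of a hyperplane, then $\partial E\cap B_{1/2}$ is a graph over that hyperplane with $C^{1,\gamma}$ norm at most $C$.

\smallskip
\noindent\textbf{(F2) Singular set} \cite{CG,DSVV}. The boundary of a $\Lambda$-minimal set is $C^{1,\gamma}$ outside a closed set of dimension at most $n-3$. At a singular point its tangent cones are nonflat minimizing cones. There are no such cones for $n=2$ \cite{SV}. For $n=3$ they would be smooth away from the vertex \cite{SV,BFV}, and they are excluded by \cite{CV} for $s$ close to $1$ and by \cite{Th} for all $s$.

\smallskip
\noindent\textbf{(F3) Density} \cite[proof of Lemma 3.1]{F2M3}. Let $s\ge1/2$ and $0\in\partial E$. If $\Ic(E\cap B_t,B_t\setminus E)\le\Ic(E\cap B_t,\Cc B_t)$ for all $t\le r$, then $|E\cap B_r|\ge c(n)r^n$.

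\smallskip
\noindent\textbf{(F4) Local limit} \cite{ADM}. Let $s_j\to1$ and let $(1-s_j)\Ic(E_j\cap B,B\setminus E_j)$ be bounded, where $B$ is a ball and $\Ic$ has order $s_j$. Then a subsequence of $E_j$ converges in $L^1(B)$ to a set $E$. Along any such subsequence, the lower limit of these quantities is at least $\alpha_{n-1}\mathrm{Per}(E,B)$.

\section{The Plateau problem for the $s$-area functional}

Let $\Gamma$ be an $(n-2)$-dimensional $C^2$ submanifold of $\R^n$, without boundary and closed as a subset. If $n=2$ and $\Gamma$ is finite, we require an even number of points. When the sides of the triangle with vertices $x,y,z$ miss $\Gamma$, let $\ell(x,y,z)$ be $+1$ or $-1$ according as they link $\Gamma$ an even or an odd number of times. The product of $\ell$ over the four faces of a tetrahedron is $1$.

If $\Sc$ is a surface with boundary $\Gamma$, let $\sigma_\Sc$ equal $-1$ on $\mathcal X(\Sc)$ and $+1$ elsewhere. Then $\sigma=\sigma_\Sc$ satisfies
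\begin{equation}\label{cocycle}
\sigma(x,y)\sigma(y,z)\sigma(z,x)=\ell(x,y,z)\quad\text{for a.e. }x,y,z .
\end{equation}
We take this as a definition, in the spirit of the double covers and line bundles of \cite{Br,GL}. A symmetric measurable function $\sigma:\R^n\times\R^n\to\{\pm1\}$ \emph{spans} $\Gamma$ if it satisfies \eqref{cocycle}. Its \emph{support}, again denoted by $\Sc$, is the closed set of points that have no neighborhood $U$ with $\sigma=1$ a.e.\ on $U\times U$. Its $s$-area $\Ac(\sigma,\Omega)$ is given by \eqref{area} with $\{\sigma=-1\}$ in place of $\mathcal X(\Sc)$.

\begin{lemma}\label{gauge}
Let $\sigma$ span $\Gamma$.
\begin{enumerate}
\item If $V$ is open, convex and disjoint from $\Gamma$, there is $v:V\to\{\pm1\}$ with $\sigma(y,z)=v(y)v(z)$ a.e.\ on $V\times V$. Moreover, $\Sc\cap V=\partial\{v=1\}\cap V$.
\item For each $x\notin\Gamma$ there is $v_x:\R^n\to\{\pm1\}$ with $\sigma(y,z)=v_x(y)v_x(z)\ell(x,y,z)$ a.e. If the half-open segment $(x,z]$ misses $\Sc$, then $v_x$ is a.e.\ constant near it.
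\item A loop disjoint from $\Sc$ links $\Gamma$ evenly; in particular $\Gamma\subset\Sc$. If a path disjoint from $\Sc$ joins $z^+,z^-\in V$, and closing it with $[z^+,z^-]$ gives a loop that links $\Gamma$ oddly, then $v(z^+)=-v(z^-)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take $v=\sigma(o,\cdot)$ with a generic $o\in V$. For (3), note that by \eqref{cocycle} the product of $\sigma$ over the sides of a generic closed polygon is the parity of its linking number, and that short sides away from $\Sc$ contribute $1$. For (2), take $v_x=\sigma(o,\cdot)\ell(o,x,\cdot)$ and use the tetrahedron $o,x,y,z$. If $y,y'$ are close to the same point of $(x,z]$, then $\sigma(y,y')=\ell(x,y,y')=1$, which gives the last claim.
\end{proof}

For $D\subset\R^n$, let $\sigma^D$ be obtained by changing the sign of $\sigma(x,y)$ when exactly one of $x,y$ lies in $D$. By \eqref{cocycle}, every function spanning $\Gamma$ has this form, and $D$ can be taken bounded if both supports are compact. If $D\subset\Omega$ and $\Ac(\sigma,\Omega)<\infty$, then
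\[
\Ac(\sigma^D,\Omega)-\Ac(\sigma,\Omega)=\Delta_\sigma(D):=\int_D\int_{\Cc D}\sigma(x,y)K(x-y)\,dydx\in(-\infty,+\infty],
\]
which does not depend on $\Omega$. We call $\sigma$ \emph{minimizing} if it has finite $s$-area relative to every ball and $\Delta_\sigma(D)\ge0$ for all bounded $D$. A \emph{solution of the Plateau problem} is a minimizing $\sigma$ with compact support.

\begin{lemma}\label{half}
Let $\sigma$ have finite $s$-area relative to every ball, and let its support miss an open half-space $H$. If $D$ is bounded, $\Delta_\sigma(D)<\infty$ and $|D\cap H|>0$, then $\Delta_\sigma(D\setminus H)<\Delta_\sigma(D)$.
\end{lemma}

\begin{proof}
Let $H=\{x_n>0\}$ and $A=D\cap H$. Since $\sigma=1$ on $H\times H$,
\[
\Delta_\sigma(D\setminus H)-\Delta_\sigma(D)=\Delta_{\sigma^D}(A)\le\Ic(A,\Cc H)-\Ic(A,H\setminus A).
\]
Truncate $K$ near the origin. Then $\sgn(y_n-x_n)K(x-y)$ has integral zero over $A\times\R^n$ and over $A\times A$, hence over $A\times\Cc A$. Removing the truncation, we get
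\[
\Ic(A,H\setminus A)=\Ic(A,\Cc H)+2\int_A\int_{(H\setminus A)\cap\{y_n<x_n\}}K(x-y)\,dydx .
\]
The first term on the right is finite and the second is positive.
\end{proof}

\begin{lemma}\label{local}
Let $\sigma$ be minimizing, $x\in\Sc$, $B_{2r}(x)\cap\Gamma=\emptyset$, and $E=\{v=-1\}\subset B_{2r}(x)$. Then $(E-x)/r$ is $\Lambda$-minimal in $B_1$, with $\Lambda=\Lambda(n,s)$. If $s\ge1/2$, both $E$ and $\Cc E$ fill at least a fraction $c(n)$ of $B_r(x)$.
\end{lemma}

\begin{proof}
For $D\subset B_r(x)$, the change of $s$-perimeter from $E$ to $E\triangle D$ differs from $\Delta_\sigma(D)$ by at most $2\Ic(D,\Cc B_{2r}(x))\le\Lambda r^{-s}|D|$. The inequality $\Delta_\sigma(E\cap B_t(x))\ge0$ gives the hypothesis of (F3), and likewise for $\Cc E$.
\end{proof}

\begin{theorem}\label{exist}
For every compact $\Gamma$ and every $s\in(0,1)$, the Plateau problem has a solution. The support of any solution lies in the convex hull of $\Gamma$. Away from $\Gamma$ it is a $C^{1,\gamma}$ hypersurface, apart from a relatively closed set of dimension at most $n-3$, which is empty if $n\le3$.
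\end{theorem}

\begin{proof}
Let $Q$ be the convex hull, and let $\sigma_0$ be the parity of the crossings with a cone over $\Gamma$ with vertex in $Q$. For a rectifiable set $T$, the area formula gives
\begin{equation}\label{crofton}
\big|\{x:[x,x+\xi]\cap T\ne\emptyset\}\big|\le\int_T|\xi\cdot\nu_T|\,d\Hc^{n-1};
\end{equation}
compare \cite[Lemma 3.1]{PPS}. Hence $\sigma_0$ has finite $s$-area relative to every ball.

For $D\subset Q\subset\Omega$ we have $\Ic(D,\Cc D)\le\Ac(\sigma_0^D,\Omega)+\Ac(\sigma_0,\Omega)$. By the compact embedding of $W^{s,1}$ in $L^1$ and Fatou's lemma, $\Delta_{\sigma_0}$ attains its minimum over the subsets of $Q$. Lemma~\ref{half}, applied to countably many half-spaces, and Fatou's lemma show that $\Delta_{\sigma_0}(D\cap Q)<\Delta_{\sigma_0}(D)$ whenever $D$ is bounded, $|D\setminus Q|>0$ and the right side is finite. This proves the first two claims. The last follows from Lemma~\ref{local} and (F2).
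\end{proof}

We call $p\in\Gamma$ \emph{regular} if, near $p$, the support is a $C^{1,\alpha}$ hypersurface with boundary $\Gamma$ for some $\alpha>0$, and \emph{singular} otherwise. If a solution has no singular points, interior or boundary, Lemma~\ref{gauge} shows that $\sigma=\sigma_\Sc$. Then $\Sc$ minimizes \eqref{area} among all compact $C^1$ surfaces in $\Omega$ with boundary $\Gamma$, for every bounded open convex $\Omega\supset\Gamma$.

\section{The first variation at a contact point}

The next lemma is a form of the Euler--Lagrange inequality of \cite{CRS}; we prove it by Cabr\'e's calibration argument \cite{Ca}. Its right side depends only on where rays \emph{first} meet the support. This will spare us any analysis of the rays that graze $\Gamma$.

\begin{lemma}\label{EL}
Let $\sigma$ be minimizing, $x\in\Sc\setminus\Gamma$ and $|\nu|=1$. Suppose that, near $x$, the support misses $P=\{x+\xi:\nu\cdot\xi>\lambda|\xi|^2\}$ for some $\lambda>0$. Choose the sign of $v_x$ so that $v_x=1$ on $P$ near $x$. Let $A(R)$ be the measure of the set of unit vectors $\omega$ such that $\omega\cdot\nu>0$ and $(x,x+R\omega]$ meets $\Sc$. Then
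\begin{equation}\label{rays}
\int_{\{\nu\cdot\xi<0,\ v_x(x+\xi)=1\}}K(\xi)\,d\xi\le\int_0^\infty A(R)\,R^{-1-s}\,dR .
\end{equation}
\end{lemma}

\begin{proof}
Fix a small ball $B=B_r(x)$ disjoint from $\Gamma$, and put $\phi(x+\xi)=\nu\cdot\xi-(\lambda+1)|\xi|^2$. For $t>0$, the set $D=B\cap\{v_x=-1\}\cap\{\phi>-t\}$ has positive measure and lies in $B_{\sqrt t}(x)$. If $y\in D$ and $z\in B\setminus D$, then $\sigma(y,z)=-v_x(z)\le-\sgn(\phi(z)-\phi(y))$. The last function is antisymmetric on $D\times D$, so
\[
0\le\Delta_\sigma(D)\le-\int_D\Big[PV\!\!\int_B\sgn(\phi(z)-\phi(y))K(z-y)\,dz+\int_{\Cc B}v_x(z)\ell(x,y,z)K(z-y)\,dz\Big]dy .
\]
Divide by $|D|$ and let $t\to0$. The level sets of $\phi$ are spheres, so the first term becomes $O(r^{1-s})$. For a.e.\ $z$ we have $\ell(x,y,z)\to1$ as $y\to x$. Hence
\begin{equation}\label{visc}
\int_{|\xi|>r}\big(v_x(x+\xi)-\sgn(\nu\cdot\xi)\big)K(\xi)\,d\xi=\int_{|\xi|>r}v_x(x+\xi)K(\xi)\,d\xi\le Cr^{1-s}.
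\end{equation}
Letting $r\to0$, we bound the left side of \eqref{rays} by the integral of $K$ over $\{\nu\cdot\xi>0,\ v_x(x+\xi)=-1\}$. By Lemma~\ref{gauge}(2), the segment $(x,x+\xi]$ meets $\Sc$ for a.e.\ such $\xi$.
\end{proof}

\begin{remark}
Where $\Sc$ is touched by balls on both sides, \eqref{visc} gives $PV\int v_x(x+\xi)K(\xi)\,d\xi=0$. This is the vanishing of the nonlocal mean curvature defined in \cite{PPS}.
\end{remark}

\section{Regular boundary points}

Write $x=(x_1,x_2,x'')$ with $x''\in\R^{n-2}$. We say that $\Gamma$ is \emph{$\ve$-flat in $B_r$} if it agrees there with the zero set of
\[
w(x)=(w_1,w_2):=(x_1,x_2)-g(x''),
\]
where $g\in C^2(\R^{n-2};\R^2)$, $g(0)=0$ and $|Dg|+|D^2g|\le\ve$. After a rigid motion and a dilation, this holds about any point of $\Gamma$ at all small scales, locally uniformly on $\Gamma$.

We first show that a minimizer lying close to a convex wedge lies inside a wedge whose edge is exactly $\Gamma$.

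\begin{lemma}\label{capture}
Let $0<a\le1$ and $0<\underline s\le s<1$. There are $\ve,\rho>0$, depending only on $n,a,\underline s$, with this property. If $\sigma$ is minimizing, $\Gamma$ is $\ve$-flat in $B_1$, and
\begin{equation}\label{nearwedge}
\Sc\cap B_1\subset\{x_1\ge a|x_2|-\ve\},
\end{equation}
then $\Sc\cap B_\rho\subset\{w_1\ge\frac a4|w_2|\}$.
\end{lemma}

\begin{proof}
Constants depend only on $n,a,\underline s$. Let $\beta=\underline s/2$ and $G(t)=\frac a2|t|+\frac a4|t|^{1+\beta}$. For $p\in\Gamma\cap B_{1/4}$ put
\[
F(y)=G(w_2(y))-w_1(y)-|y-p|^2 .
\]
We claim that $F\le0$ on $\Sc\cap B_1$. Taking $p=(g(y''),y'')$ then gives $\frac a2|w_2|-w_1\le|w|^2$ on $\Sc$ near the origin, and this implies the lemma.

By \eqref{nearwedge}, $F(y)\le C\ve-|y-p|^2$ on $\Sc\cap B_1$. If the claim fails, $F$ has a positive maximum over this set at a point $x\notin\Gamma$ with $|x-p|\le C\sqrt\ve$. Put $r=|w(x)|/2\le C\sqrt\ve$, so that $B_r(x)$ misses $\Gamma$. With the convention $G'(0)=0$, let
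\[
N=G'(w_2(x))\nabla w_2(x)-\nabla w_1(x)-2(x-p),\qquad \nu=N/|N| .
\]
Then $N=(-1,N_2,0)+O(\sqrt\ve)$ with $|N_2|\le1$. The function $G$ is convex, and $G''\ge cr^{\beta-1}$ on $(-4r,4r)$ as a distribution. Therefore
\begin{equation}\label{convexF}
F(x+\xi)-F(x)\ge N\cdot\xi-2|\xi|^2+cr^{\beta-1}\big(w_2(x+\xi)-w_2(x)\big)^2\chi_{B_r}(\xi).
\end{equation}
In particular $\nu\cdot\xi\le3|\xi|^2$ whenever $x+\xi\in\Sc\cap B_1$. So Lemma~\ref{EL} applies with $\lambda=3$ and $A(R)\le C\min\{R,1\}$, and the right side of \eqref{rays} is at most $C/(1-s)$.

Next, $v_x=1$ on $\{F>F(x)\}\cap B_{r/100}(x)$. Indeed, moving a point of this set a distance $r/2$ in the direction $-e_1$ increases $F$, hence avoids $\Sc$, and ends in $P$. By \eqref{convexF}, this set contains $x+\xi$ whenever
\[
|\xi|<r/100,\qquad|\xi_2|\ge|\xi|/10,\qquad -c'r^{\beta-1}|\xi|^2<\nu\cdot\xi<0,
\]
provided $c'$ and $\ve$ are small. The hyperplane $\nu^\perp$ contains a unit vector whose second component exceeds $1/2$. So the left side of \eqref{rays} is at least
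\[
cr^{\beta-1}\int_0^{r/100}t^{-s}\,dt\ge\frac{c\,r^{-\underline s/2}}{1-s}.
\]
This is a contradiction when $\ve$ is small.
\end{proof}

Now we show that the wedge closes up at a geometric rate. The iteration follows the pattern of the H\"older estimate in \cite{Si}, with the angle about $\Gamma$ as the unknown.

\begin{lemma}\label{decay}
Let $\sigma$ be minimizing, let $\Gamma$ be $\frac1{100}$-flat in $B_1$, and let $w(\Sc\cap B_1)$ lie in a closed sector $W_0$ of opening $\theta_0\in(0,\pi)$. There are $\alpha,C>0$, depending on $n,s,\theta_0$, and for each $p\in\Gamma\cap B_{1/4}$ a unit vector $e(p)\in\R^2$, such that
\begin{equation}\label{angle}
\big|w(x)-|w(x)|e(p)\big|\le C|w(x)|\,|x-p|^\alpha\quad\text{for all }x\in\Sc\cap B_1 .
\end{equation}
\end{lemma}

\begin{proof}
We choose a small $\kappa$, then $\alpha\le\min\{\kappa,s/2\}$, then $r_0\le1/2$ with $r_0^s\le\kappa\theta_0/2$. Within the proof, $c$ and $C$ depend only on $n,s,\theta_0$. Put $r_k=8^{-k}r_0$. It suffices to find nested sectors $W_k$ of opening $\theta_k=8^{-\alpha k}\theta_0$ that contain $w(\Sc\cap B_{r_k}(p))$.

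Suppose $W_0,\dots,W_k$ are found. Rescale $B_{r_k}(p)$ to $B_1$, and rotate so that $W_k=\{|w_2|\le\tau w_1\}$. Here $\tau=\tan(\theta_k/2)\le\tau_0:=\tan(\theta_0/2)$. Then $|D^2w|\le r_k\le r_k^s\le\kappa\tau$. With $\phi=w_2-\tau w_1$, the earlier steps give
\begin{equation}\label{tail}
\phi\le C\tau R\big((8R)^\alpha-1\big)\quad\text{on }\Sc\cap B_R,\qquad1\le R\le1/(2r_k).
\end{equation}

Fix $b=b(\tau_0)>0$ so small that
\[
Z=\{b<w_1<2b,\ |w_2|<4b(\tau_0+1),\ |x''|<b\}\subset B_{1/2}.
\]
On the convex hull $V$ of $Z$ we have $w_1\ge b/2$. Let $v$ be as in Lemma~\ref{gauge}(1). The connected sets $Z^\pm=Z\cap\{\pm w_2>\tau w_1\}$ miss $\Sc$, and they are joined by an arc that passes behind $\Gamma$ outside the wedge. By Lemma~\ref{gauge}(3) we may assume $v=\pm1$ on $Z^\pm$. After reflecting $x_2$ and changing the sign of $v$ if necessary, $v=1$ on at least half of $Z\cap\{|w_2|\le\tau w_1\}$. Hence
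\[
U=Z\cap\{v=1\}\cap\{-\tau w_1\le w_2\le\tau w_1/2\}\quad\text{satisfies}\quad|U|\ge c\tau .
\]

Let $\zeta\in C_c^\infty(B_{1/4};[0,1])$ equal $1$ on $B_{1/8}$, and let $F=\phi+\kappa\tau\zeta w_1$. We claim that $F\le0$ on $\Sc\cap B_1$. Then $w(\Sc\cap B_{1/8})$ lies in a subsector of $W_k$ of opening at most $(1-c\kappa)\theta_k$. This completes the induction if $8^{-\alpha}\ge1-c\kappa$.

If the claim fails, $F$ has a positive maximum over $\Sc\cap B_1$ at some $x\in B_{1/4}$. There $w_1(x)>0$ and $|\phi(x)|\le\kappa\tau$. Let $N=\nabla F(x)$ and $\nu=N/|N|$; note that $|N|\ge1/2$. Taylor's formula gives
\begin{align}
N\cdot(y-x)&\le C\kappa\tau|y-x|^2&&\text{for }y\in\Sc\cap B_1,\label{T1}\\
N\cdot(y-x)&=\phi(y)+O(\kappa\tau R+r_kR^2)&&\text{for }y\in B_R,\ R\ge1.\label{T2}
\end{align}
By \eqref{T1}, Lemma~\ref{EL} applies at $x$.

Since $|D^2w|$ is small, $w_1>0$ on every segment from $x$ to $V$. So $\ell(x,\cdot,\cdot)=1$ on $V\times V$, and $v_x=\pm v$ on $V$. If $z\in Z^+$ has $\phi(z)\ge b$, then $(x,z]$ misses $\Sc$ by \eqref{T1} and \eqref{T2}. Thus the sign is $+$. On $U$ we have $\phi\le-\tau b/2$, hence $N\cdot(y-x)<0$. So the left side of \eqref{rays} is at least $c\tau$.

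By \eqref{T1}, $A(R)\le C\kappa\tau R$ for $R\le1/2$. By \eqref{tail} and \eqref{T2},
\[
A(R)\le C\kappa\tau+C\tau\big((16R)^\alpha-1\big)+C\min\{1,r_kR\}\quad\text{for }R\ge1/2 .
\]
So the right side of \eqref{rays} is at most $C(\kappa\tau+\alpha\tau+r_k^s)\le C\kappa\tau$. This is a contradiction for small $\kappa$.
\end{proof}

\begin{theorem}\label{epsreg}
Under the hypotheses of Lemma~\ref{capture}, every point of $\Gamma\cap B_{\rho/8}$ is regular.
\end{theorem}

\begin{proof}
We may assume $\ve\le1/100$. After rescaling $B_\rho$ to $B_1$, Lemma~\ref{decay} applies. By Lemma~\ref{gauge}(3), $\Sc\setminus\Gamma$ has points arbitrarily close to each $p\in\Gamma$. Using \eqref{angle} at such points gives $|e(p)-e(q)|\le C|p-q|^\alpha$. Let $\Pi_p$ be the hyperplane through $p$ spanned by $T_p\Gamma$ and $(e(p),0)$. Its direction is a H\"older function of $p$.

Let $x\in\Sc\setminus\Gamma$ be close to $\Gamma\cap B_{1/8}$, and put $\delta=|w(x)|$ and $p=(g(x''),x'')$. The ball $B_{\delta/2}(x)$ misses $\Gamma$, and by \eqref{angle} the support lies there within $C\delta^{1+\alpha}$ of $\Pi_p$. By Lemma~\ref{local} and (F1), $\Sc\cap B_{\delta/8}(x)$ is a graph over $\Pi_p$ with bounded rescaled $C^{1,\gamma}$ norm. Interpolation gives $\alpha'>0$ such that, for $y\in\Sc\cap B_{\delta/16}(x)$,
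\begin{equation}\label{tilt}
\angle(T_y\Sc,\Pi_p)\le C\delta^{\alpha'},\qquad\angle(T_y\Sc,T_x\Sc)\le C(|x-y|/\delta)^\gamma .
\end{equation}
To compare the tangent planes at two points $x,y$, use the second bound if $|x-y|\le\delta^2$, and the first bound at both points otherwise. It follows that the tangent plane is uniformly H\"older continuous on $\Sc\setminus\Gamma$ near $\Gamma\cap B_{1/8}$.

Finally fix $q\in\Gamma\cap B_{1/8}$ and rotate so that $e(q)=e_1$. Near $q$ we have $\Sc\subset\{|w_2|\le w_1/100\}$. Each line parallel to $e_2$ that passes near $q$ with $w_1>0$ meets $\Sc$ in this wedge; otherwise a small rectangle linking $\Gamma$ would miss $\Sc$. By the local graph property and \eqref{tilt}, it does so only once. Thus, near $q$, the support is a graph over $\{w_1\ge0\}$ whose gradient is H\"older continuous up to the boundary.
\end{proof}

\begin{corollary}\label{extreme}
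Let $\Gamma$ be compact and $s\in(0,1)$. If a closed ball contains $\Gamma$ and has $p\in\Gamma$ on its boundary, then $p$ is regular for every solution of the Plateau problem. In particular, if $\Gamma$ lies on the boundary of a uniformly convex $C^2$ body, all its points are regular.
\end{corollary}

\begin{proof}
Take $p=0$, $T_p\Gamma=\{x_1=x_2=0\}$, and $e_1$ pointing to the center of the ball. On $\Gamma$ we have $x_1\ge c|x|^2$ and $|x_2|\le C|x|^2$. So $\Gamma$ lies in a convex wedge $\{x_1\ge a|x_2|\}$, and by Theorem~\ref{exist} so does $\Sc$. Dilate and apply Theorem~\ref{epsreg}.
\end{proof}

\section{Boundary regularity for $s$ close to $1$}

The constants $\ve$ and $\rho$ in Theorem~\ref{epsreg} do not degenerate as $s\to1$. We can therefore verify its hypothesis by comparison with classical minimizers. Let $L=\{x_1=x_2=0\}$. We identify a rectifiable chain mod $2$ with the set that carries it.

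\begin{lemma}\label{compact}
Let $s_j\to1$, and let $\sigma_j$ be minimizing of order $s_j$, with support $\Sc_j$ and with boundary $\frac1j$-flat in $B_4$. Along a subsequence, all limit points of $\Sc_j$ in $B_3$ lie in the support of a chain $T$ that has boundary $L$ and minimizes area mod $2$ in $B_3$.
\end{lemma}

\begin{proof}
Let $\Phi_j=(w,x'')$ be the map that flattens the $j$-th boundary. It tends to the identity in $C^1_{\rm loc}$. Let $P=\{x_2=0,\ x_1\ge0\}$, and let $\pi_j$ be the parity of the crossings with $\Phi_j^{-1}(P)$. By \eqref{cocycle}, $\sigma_j=\pi_j^{U_j}$ on $B_4\times B_4$ for some $U_j\subset B_4$. Put
\[
\Ec_j(\sigma,B)=\frac{1-s_j}2\iint_{(B\times B)\cap\{\sigma=-1\}}K(x-y)\,dxdy .
\]
From $\Delta_{\sigma_j}(U_j)\ge0$ and \eqref{crofton} we get
\[
\Ec_j(\sigma_j,B_4)\le\Ec_j(\pi_j,B_4)+(1-s_j)\Ic(B_4,\Cc B_4)\le C.
\]
By (F4), a subsequence of $U_j$ converges to a set $U$ of finite perimeter. Let $T=P+\partial^*U$ mod $2$.

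On a ball whose closure misses $L$, the sets given by Lemma~\ref{gauge}(1) converge to a set with reduced boundary $T$. The density bound in Lemma~\ref{local} then shows that limit points of $\Sc_j$ lie in $\spt T$. Applying (F4) to disjoint balls of this kind gives, for $r<3$,
\[
\alpha_{n-1}\Hc^{n-1}(T\cap B_r)\le\liminf_j\Ec_j(\sigma_j,B_r).
\]

A competitor for $T$ has the form $T'=P+\partial^*U'$ with $U'\triangle U\Subset B_r$. Put $U_j'=\Phi_j^{-1}(U')$, $\sigma_j'=\pi_j^{U_j'}$ and $D_j=U_j\triangle U_j'$. Almost every segment with $\sigma_j'=-1$ meets $\Phi_j^{-1}(T')$. So \eqref{crofton} gives, for $r<r'<3$,
\[
\limsup_j\Ec_j(\sigma_j',B_{r'})\le\alpha_{n-1}\Hc^{n-1}(T'\cap\overline B_{r'}).
\]
For $r<t<(r+r')/2$, the inequality $\Delta_{\sigma_j}(D_j\cap B_t)\ge0$ implies
\[
\Ec_j(\sigma_j,B_r)\le\Ec_j(\sigma_j',B_{r'})+(1-s_j)\Ic\big(B_t,(D_j\cap B_{r'})\setminus B_t\big)+(1-s_j)\Ic(B_t,\Cc B_{r'}).
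\]
The last term tends to $0$ uniformly in $t$. The integral in $t$ of the middle term is at most $C|(D_j\cap B_{r'})\setminus B_r|$, which also tends to $0$. We average in $t$, let $j\to\infty$, and let $r'\downarrow r$ for a generic $r$. This shows that $T$ is minimizing.
\end{proof}

The next fact is classical; we include the short argument.

\begin{lemma}\label{classical}
Let $\Sigma(T)$ be the set of points of $L\cap B_3$ at which no tangent cone of $T$ is a half-hyperplane. Then $\dim\Sigma(T)\le n-4$, and $\Sigma(T)$ is empty if $n\le3$.
\end{lemma}

\begin{proof}
Comparison with cones gives the monotonicity formula at points of $L$. So tangent cones exist, have boundary $L$, and are minimizing. By dimension reduction \cite{Wh}, it suffices to show that a minimizing cone in $\R^3$ whose boundary is a line is a half-plane. (For $n=2$, take a product with $\R$.)

Away from the line, such a cone is locally a minimizing boundary, hence smooth. Its link therefore consists of disjoint geodesics of the sphere with two poles removed. An odd number of them are meridians, and this leaves no room for a full great circle. If there were three or more, two adjacent half-planes would meet at an angle less than $\pi$, and cutting the corner would save area.
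\end{proof}

\begin{theorem}\label{near1}
There is a universal constant $s_1<1$ with this property. If $n\le3$, $s>s_1$ and $\Gamma$ is compact, every solution of the Plateau problem is a compact embedded $C^{1,\alpha}$ hypersurface with boundary $\Gamma$.

If $n\ge4$ and $k>n-4$, there is $s_1(n,k)<1$ such that, for $s>s_1(n,k)$, the singular boundary points of every minimizing $\sigma$ form a set of $\Hc^k$-measure zero.
\end{theorem}

\begin{proof}
We claim that the following holds if $s$ is close to $1$ and $\Gamma$ is flat enough in $B_4$. For $n\le3$, there are no singular boundary points in $\overline B_1$. For $n\ge4$, they are covered by finitely many balls centered on $\Gamma\cap B_2$, with radii $r_i\le1/4$ and $\sum r_i^k\le1/2$.

If not, take a sequence of counterexamples as in Lemma~\ref{compact}. Let $X\subset L\cap\overline B_1$ be the compact set of limit points of their singular boundary points in $\overline B_1$. Let $\ve,\rho$ be the constants of Lemma~\ref{capture} for $a=1$ and $\underline s=1/2$. If $p\in(L\cap\overline B_1)\setminus\Sigma(T)$, then for some small $r$ the set $\spt T\cap\overline B_{2r}(p)$ lies within $\ve r/4$ of a half-hyperplane bounded by $L$. For large $j$, Theorem~\ref{epsreg} then shows that $\sigma_j$ has no singular boundary points in $B_{\rho r/16}(p)$. Thus $X\subset\Sigma(T)$.

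By Lemma~\ref{classical}, $X$ is empty if $n\le3$, and $\Hc^k(X)=0$ otherwise. A sufficiently fine finite open cover of $X$ also covers the singular boundary points of $\sigma_j$ in $\overline B_1$ for large $j$. Recentering its balls and doubling their radii gives a contradiction.

The claim applies at all small scales about every point of $\Gamma$. For $n\ge4$ we iterate it. For $n\le3$ we combine it with Theorem~\ref{exist}.
\end{proof}

\begin{remark}
The restriction $n\le3$ in the first statement is necessary. A projective plane embedded in $\R^4$ has nonzero normal Euler number \cite{Ma}. It has no continuous unit normal field, so every solution has a singular boundary point.
\end{remark}

\section{Singular boundary points for $s$ close to $0$}

We now show that Theorem~\ref{near1} fails for small $s$, in every dimension.

\begin{theorem}\label{five}
For every $n\ge2$ there is $s_0>0$ with this property. For each $s<s_0$ there is a union $\Gamma$ of six disjoint round $(n-2)$-spheres for which the Plateau problem has exactly one solution, and every point of one of the spheres is singular. Along that sphere the support consists of five sheets, contained in five disjoint thin wedges.
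\end{theorem}

We rotate a planar star with five arms about a distant axis, and minimize among surfaces confined near the rotated star. The angles between the sheets turn out to be unstable as one descends to small scales. We tune the position of the outer spheres to suppress this instability, and then show that the confinement is inactive.

\subsection*{The planar star}
Let $\theta_j=2\pi j/5$ for $j\in\mathbb Z/5$, and define $(\mathsf Ca)_j=\sum_{|i|\le2}(-1)^ia_{j+i}$. On the plane of odd vectors, $a_{-j}=-a_j$, the matrix $\mathsf C$ has eigenvalues $1\pm\sqrt5$. The corresponding unit eigenvectors $b^+$ and $b^-$ are proportional to $(\sin2\theta_j)$ and $(\sin\theta_j)$.

For small $|t|$, put
\[
p_j=e^{i(\theta_j+tb_j^+)},\qquad Y=\bigcup_j[0,p_j]\subset\mathbb C .
\]
Call $0,p_0,\dots,p_4$ the \emph{nodes}, and let $d$ be the smaller of $1$ and the distance to the nodes. No arm is vertical. Fix a smooth $\varrho:(0,1)\to(0,1)$ that equals $\min\{\lambda,1-\lambda\}$ outside $[\frac13,\frac23]$, and define the \emph{lenses}
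\[
N_j(\kappa)=\{\lambda p_j+iy:0<\lambda<1,\ |y|<\kappa\varrho(\lambda)\},\qquad N(\kappa)=\bigcup_jN_j(\kappa).
\]

For $\zeta\notin Y$, let $M(\zeta)$ be the measure of the directions whose rays from $\zeta$ cross $Y$ an even number of times, minus the measure of the others. In a thin lens about the $j$-th arm, $M_j:=M\sgn y$ is smooth. Up to a constant, it is a sum over the nodes $p$ of terms $M_{j,p}=\pm2\arg(p-\zeta)$. For the two ends $p$ of that arm, $\partial_yM_{j,p}\ge c/|\zeta-p|$.

\begin{lemma}\label{star}
For all small $\kappa$, and $|t|$ small depending on $\kappa$,
\[
M\ge c(\kappa)\ \text{ outside }N(\kappa),\qquad|M_j|\le C|t|\ \text{ on }[0,p_j],\qquad\partial_yM_j\ge c/d\ \text{ in }N_j(4\kappa).
\]
\end{lemma}

\begin{proof}
First let $t=0$. Let $Q$ be the pentagon spanned by the $p_j$, and let $T=Q\cap\{0<\arg\zeta<\pi/5\}$. Seen from $T$, the nodes have a fixed cyclic order, so $M$ is bounded and harmonic in $T$. We examine the three sides of $T$.

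On the side $[0,p_0]$, $M=0$ by symmetry. On the side contained in $[p_0,p_1]$, half of the rays miss $Y$ and those through $[p_3,p_4]$ cross it twice, so $M\ge c$. On the third side, the odd rays are those through $[p_1,p_2]$ and $[p_4,p_0]$. Each of these segments subtends an angle less than $\pi/2$: its midpoint is at distance at least $\cos\frac\pi5\sin\frac{2\pi}5$, which exceeds its half-length $\sin\frac\pi5$. So $M\ge c$ there too.

By the maximum principle, $M(\zeta)$ is at least $c$ times the sum of the angles at $0$ and $p_0$ of the triangle $0,p_0,\zeta$. By symmetry, $M\ge c\dist(\cdot,Y)/d$ in $Q$. Outside $Q$, the rays that miss $Q$ give $M\ge c\min\{1,\dist(\cdot,Q)/d\}$. Since $M\ge c$ on $\partial Q$ and $|\nabla M|\le C/d$, we get $M\ge c$ outside $Q$.

On each arm, $M_j$ vanishes and has normal derivative at least $c/d$. As $|D^2M_j|\le C/d^2$, the lemma follows for $t=0$. Passing to $t\ne0$ changes the angles at corresponding points by $O(|t|)$, and their gradients by $O(|t|/d)$.
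\end{proof}

\subsection*{The confined problem}
For $x=(\hat x,x_n)\in\R^{n-1}\times\R$ and large $R$, let $\bar x=(|\hat x|-R)+ix_n$. We pull back planar sets and functions by $x\mapsto\bar x$, keeping their names. Let $\Gamma$ be the preimage of the nodes, and let $\sigma_0$ be the parity of the crossings with $Y$. Each node is an end of an odd number of arms, so $\sigma_0$ spans $\Gamma$. Call $\sigma$ \emph{confined} if $\sigma=\sigma_0^A$ with $A\subset N(\delta)$.

The parameters $\kappa,\eta,\delta,\ve,r_0,s,1/R$ are chosen small in this order, and $|t|\le\ve$. The constants $c,C$ never depend on $s$, $R$, $t$ or $A$.

Let $\rho$ be a Lipschitz function comparable to $d$ that equals $\varrho(\lambda)$ on $N(4\kappa)$. We split the kernel with the cutoff
\[
\psi(x,z)=\min\Big\{1,\Big(2-\frac{|x-z|}{\eta\min\{\rho(x),\rho(z)\}}\Big)_+\Big\}.
\]
Take $\eta$ so small that a segment $[x,z]$ with $\psi(x,z)>0$ misses $\Gamma$, and lies in $N_j((i+1)\kappa)$ if it meets $N_j(i\kappa)$, for $i=1,2,3$. For confined $\sigma$ and bounded $D$,
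\begin{equation}\label{split}
\Delta_\sigma(D)=\Fc(D)-\int_D\int_D\sigma(1-\psi)K,\qquad\Fc(D):=\int_D\int_{\Cc D}\sigma\psi K+\int_Dm,
\end{equation}
where $m(x)=\int\sigma(x,z)(1-\psi(x,z))K(x-z)\,dz$. On $N(4\kappa)$ put $v=(1-2\chi_A)\sgn y$ and $f=vm$. The construction rests on the factor $1/s$ in the next lemma, which is absent from the lemma after it.

\begin{lemma}\label{monotone}
For every confined $\sigma$, $\partial_nf\ge c\,s^{-1}d^{-1-s}$ in $N(4\kappa)$.
\end{lemma}

\begin{proof}
Differentiating $(1-\psi)K$ contributes $O(d^{-1-s})$. By \eqref{cocycle}, as $x$ moves vertically, $v(x)\sigma(x,z)$ changes sign exactly when $[x,z]$ crosses $\Gamma$. This happens at the points $z=x+\mu(p-x)$ with $p\in\Gamma$ and $\mu>1$. By the area formula, these sign changes contribute
\begin{equation}\label{shadow}
2\int_\Gamma\frac{|\det(e_n,p-x,T_p\Gamma)|}{|p-x|^{n+s}}\int_1^\infty\epsilon(p,\mu)\frac{\mu-1}{\mu^{2+s}}\,d\mu\,d\Hc^{n-2}(p),
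\end{equation}
where $T_p\Gamma$ stands for an orthonormal basis and $\epsilon=\pm1$ is the sign of the jump.

Consider first the product of the planar picture with $\R^{n-2}$, and let $x\in N_j(4\kappa)$. The ray from $\bar x$ through a node keeps a distance $cd$ from the other nodes. Beyond the node it avoids $N(\delta)$, at a definite angle: it either leaves the pentagon or runs between two arms. So $\epsilon$ depends neither on $A$ nor on $\mu$, and \eqref{shadow} equals
\[
\frac{c_s}{s(1+s)}\sum_p|\bar x-p|^{-s}\,\partial_yM_{j,p},\qquad c_s:=\int_{\R^{n-2}}(1+|u|^2)^{-\frac{n+s}2}du ,
\]
with $c_s=1$ if $n=2$. The number $c_s$ is bounded above and below independently of $s$. By Lemma~\ref{star}, the sum is at least $\partial_yM_j+c(d^{-s}-1)/d-Cs\ge cd^{-1-s}$.

In both the product and the rotated picture, $\Hc^{n-2}(\Gamma\cap B_r(x))\le Cr^{n-2}$. So the part of \eqref{shadow} with $\mu>L$ or $|p-x|>Ld$ is $O(s^{-1}L^{-s}d^{-1-s})$, which is negligible for $L=L(s)$ large. On the remaining part, the rotated picture, magnified by $1/d$ about $x$, approaches the product picture in $C^1$ as $R\to\infty$, uniformly in $x$. Because of the margins noted above, the signs $\epsilon$ agree for large $R$. The lemma follows.
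\end{proof}

\begin{lemma}\label{schur}
Let $h$ be the vertical distance to some measurable graph in each $N_j(3\kappa)$, and let $h=d$ elsewhere. For $D\subset\{|x_n|\le1\}$,
\[
\int_D\int_D(1-\psi)K\le C\int_Dh\,d^{-1-s}.
\]
\end{lemma}

\begin{proof}
Cover the slab minus $\Gamma$ by Whitney cubes $Q$ of side $d_Q$ comparable to $d$, and let $a_Q=|D\cap Q|/|Q|$. Since $|Q\cap\{h<\mu d_Q\}|\le C\mu|Q|$, we have $\int_{D\cap Q}h\ge ca_Q^2d_Q|Q|$. Also,
\[
(1-\psi)K\le k(x,z):=C\big(d(x)+d(z)+|x-z|\big)^{-n-s}.
\]
The integral of $1/d$ over the part of any ball of radius $r$ covered by the cubes is at most $Cr^{n-1}$. Hence $\int_{\bigcup Q}k(x,z)d(z)^{-1}dz\le Cd(x)^{-1-s}$. Now sum over pairs of cubes, using $2a_Qa_{Q'}\le a_Q^2d_Q/d_{Q'}+a_{Q'}^2d_{Q'}/d_Q$. The left side of the lemma is at most $C\sum_Qa_Q^2d_Q^{-s}|Q|$.
\end{proof}

Let $Z_j$ be the vertical cylinder $\{0<\lambda<1\}$ through the $j$-th lens. On it define $k_j=\psi K$ using $\rho=\varrho(\lambda)$. This kernel is invariant under vertical translations. For $0<\omega\le3\kappa$, let $\mathcal K_j(\omega)$ be the class of sets $F\subset Z_j$ with $\{y<-\omega\varrho\}\subset F\subset\{y<\omega\varrho\}$, and put
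\[
P_j(F)=\int_F\int_{Z_j\setminus F}k_j,\qquad\Gc_j(F)=P_j(F)+\int_{F\cap N_j(3\kappa)}f .
\]
A confined $\sigma$ determines sets $E_j\in\mathcal K_j(\delta)$, equal to $\{v=-1\}$ in the lens. For $D\subset N(3\kappa)$,
\begin{equation}\label{sum}
\Fc(D)=\sum_j\big[\Gc_j\big(E_j\triangle(D\cap N_j(3\kappa))\big)-\Gc_j(E_j)\big].
\end{equation}

\begin{lemma}\label{graph}
If $E$ minimizes $\Gc_j$ in $\mathcal K_j(\omega)$, then $E$ is a subgraph. With $h$ the vertical distance to the graph,
\[
\Gc_j(F)-\Gc_j(E)\ge\frac cs\int_{E\triangle F}h\,d^{-1-s}\quad\text{for all }F\in\mathcal K_j(\omega).
\]
\end{lemma}

\begin{proof}
Let $E_\tau=E+\tau e_n$ for $\tau\ge0$, and let $U=F\setminus E_\tau$. By submodularity, translation invariance and minimality,
\[
P_j(F)-P_j(F\cap E_\tau)\ge P_j\big(E\cup(U-\tau e_n)\big)-P_j(E)\ge-\int_Uf(x-\tau e_n)\,dx .
\]
By Lemma~\ref{monotone}, therefore,
\[
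\Gc_j(F)-\Gc_j(F\cap E_\tau)\ge\frac{c\tau}s\int_{F\setminus E_\tau}d^{-1-s}.
\]
With $F=E$, this shows that $E\subset E_\tau$ for all $\tau$, so $E$ is a subgraph. For $F\supset E$, apply it to $F\cap E_{\tau_{i+1}}$ with $\tau=\tau_i$, and sum over finer and finer partitions $0=\tau_0<\tau_1<\cdots$. This gives the claim for such $F$. The case $F\subset E$ is symmetric, and the general case follows by submodularity.
\end{proof}

We also need barriers. Let $\gamma(\hat x)$ be $C^2$ with $|D\gamma|+\varrho|D^2\gamma|\le C$, and put $\phi(x)=x_n-\gamma(\hat x)$ and
\[
H_\gamma(\hat x)=PV\!\!\int\sgn(\phi(z)-\phi(x))k_j(x,z)\,dz=O(\varrho^{-s}).
\]
If $F\in\mathcal K_j(3\kappa)$ and $U=F\cap\{\phi>0\}$ lies in $N_j(3\kappa)$, the antisymmetry argument of Lemma~\ref{EL} gives
\begin{equation}\label{barrier}
\Gc_j(F)-\Gc_j(F\setminus U)\ge\int_U(H_\gamma+f).
\end{equation}
There is a symmetric inequality for adding the part of $\Cc F$ below the graph.

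\begin{lemma}\label{unique}
For each $t$ there is exactly one confined $\sigma$ of least $s$-area. Its sets $E_j$ minimize the associated functionals $\Gc_j$ in $\mathcal K_j(\delta)$. It is invariant under $O(n-1)$ and under $x_n\mapsto-x_n$, and the set $A$ depends continuously on $t$ in $L^1$.
\end{lemma}

\begin{proof}
A minimizer $\sigma$ exists as in Theorem~\ref{exist}. The direct method also gives minimizers $\widetilde E_j$ of its functionals $\Gc_j$ in $\mathcal K_j(\delta)$. Let $D=\bigcup_jE_j\triangle\widetilde E_j$, and let $h$ refer to the $\widetilde E_j$. By \eqref{split}, \eqref{sum} and Lemmas~\ref{schur} and~\ref{graph},
\[
0\le\Delta_\sigma(D)\le(C-c/s)\int_Dh\,d^{-1-s}.
\]
So $E_j=\widetilde E_j$. The same lemmas now give $\Delta_\sigma(D')>0$ for every $D'\subset N(\delta)$ of positive measure. This proves uniqueness, and hence the symmetries.

As $t'\to t$, there are bi-Lipschitz maps tending to the identity in the Lipschitz norm that carry the star and lenses for $t$ to those for $t'$. Transport $A$ by these maps. After a change of variables, the parity of a pair $(x,z)$ can change only if $\dist(x,\Gamma)\le C|x-z|$, and it converges a.e. The kernel is integrable over such pairs with one point in a given ball, so the $s$-areas converge. Together with compactness, Fatou's lemma and uniqueness, this gives continuity in $t$.
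\end{proof}

\subsection*{Tuning the boundary}
From now on $\sigma$ is the confined minimizer. Let $\bar\sigma$ be its planar section, that is, the parity of the crossings with $Y\subset\mathbb C$, modified on the planar set $A$.

We may replace $\sigma$ by $\bar\sigma$, and the rotated picture by the product picture, in any integral against $K(x-z)\,dz$ with a weight bounded by $1$. The error is at most $1$ when $R$ is large. Indeed, the region $|\xi|>L$, where $\xi=z-x$, contributes $O(L^{-s}/s)$. If $|\bar x|>2L$, both parities equal $1$ for $|\xi|<L$. Otherwise, use normal coordinates on the orbit of $x$. They change $K\,dz$ by a factor $1+O(|\xi|/R)$. The planar image of $[x,z]$ deviates from its chord by at most $C\mu|\xi|^2/R$ at parameter $\mu\in[0,1]$. The two parities differ only if a node $p$ lies between the two curves, and then $\bar z-\bar x$ is within $C|\xi|^2/R$ of the line $\R(p-\bar x)$. So the total error from $|\xi|<L$ is $O(L^{1-s}/R)$.

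Integrating over $\R^{n-2}$ turns $K$ into $c_s|\bar x-\bar z|^{-2-s}$. Let $p$ be the node nearest to $\bar x$. Recentering this kernel at $p$ costs $O(d^{-s})$, and distant points $\bar z$ see the parity of an entire ray. Hence
\begin{equation}\label{expansion}
\frac{m(x)}{c_s}=\int_{2d}^{1/5}\Big(\int_0^{2\pi}\bar\sigma(\bar x,p+ue^{i\varphi})\,d\varphi\Big)\frac{du}{u^{1+s}}+(1-2\chi_A(x))\frac{M(\bar x)}s+O(d^{-s}),
\end{equation}
where the first term is omitted if $d\ge1/10$.

For the star with $t=0$ and $A=\emptyset$, the inner integral is twice the angle at $p$ between $\bar x$ and the nearest arm. This holds for $p=p_j$, and also for $p=0$ by \eqref{circle} below. Outside $N(\kappa)$ it is therefore at least $c(\kappa)-C(\delta+\ve)$ for our $\sigma$. With Lemma~\ref{star}, this gives
\begin{equation}\label{outside}
m\ge c\,s^{-1}d^{-s}\quad\text{outside }N(\kappa).
\end{equation}

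For $u\le1/5$, let $\vartheta_j(u)$ be the angular displacement of the $j$-th sheet from $\theta_j$ on the circle $|\zeta|=u$. That is, $\vartheta_j(u)$ is $tb_j^+$, plus the angular measure of $A\cap N_j(\delta)$ on the counterclockwise side of the arm, minus that on the clockwise side. The vector $\vartheta$ is odd, by the reflection symmetry.

Let $\bar x=re^{i\theta}\in N_j(4\kappa)$ with $r\le3r_0$, and let $o_j=\sgn\cos\theta_j$. As $\varphi$ runs from $\theta-\pi$ to $\theta+\pi$, it passes the sheets $j-2,\dots,j+2$, and the parity changes at each. Thus, for $2r<u<1/5$,
\begin{equation}\label{circle}
v(x)\int_0^{2\pi}\bar\sigma(\bar x,ue^{i\varphi})\,d\varphi=2o_j\big(\theta-\theta_j-(\mathsf C\vartheta(u))_j\big).
\end{equation}
With three arms the coefficient of $\theta$ would have the opposite sign; this is why we use five. In the same way, $M_j=2o_j(\theta-\theta_j-t(\mathsf Cb^+)_j)+O(r)$. Redefine $\vartheta(u)=tb^+$ for $u>r_0$, and introduce the average
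\[
a(r)=s\int_r^\infty\vartheta(u)\Big(\frac ru\Big)^s\frac{du}u .
\]
Then \eqref{expansion} becomes
\begin{equation}\label{center}
\frac{s\,r^s}{2c_s}f(x)=o_j\big(\theta-\theta_j-(\mathsf Ca(r))_j\big)+O(r_0)+O(s|\log r_0|).
\end{equation}

\begin{lemma}\label{shoot}
There is $t\in[-\ve,\ve]$ such that $|a(r)|\le2\ve$ for all $r>0$.
\end{lemma}

\begin{proof}
We first show that, for a.e.\ $r\le r_0$,
\begin{equation}\label{track}
|a(r)|\le4\ve\quad\Longrightarrow\quad|\vartheta(r)-\mathsf Ca(r)|\le\ve .
\end{equation}
Since $\ve\ll\delta$, the ray at angle $\theta_j+(\mathsf Ca(r))_j+o_j\ve/3$ runs inside $N_j(\delta)$ near the origin. Let $\gamma$ be a graph that follows this ray for $\lambda\in[3r/4,5r/4]$, never goes below it, and lies above the lens for $\lambda\notin[r/2,2r]$. Over the radii involved, $a$ varies by $O(s)$. So \eqref{center} gives $f\ge c\ve s^{-1}r^{-s}>|H_\gamma|$ in the part of the lens above $\gamma$. By \eqref{barrier} and Lemma~\ref{unique}, $E_j$ lies below $\gamma$. The symmetric barrier gives the opposite bound. Hence each component of $\vartheta-\mathsf Ca$ is at most $\ve/3$ in absolute value, which proves \eqref{track}.

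In the variable $\tau=s\log(r_0/r)$ we have $a'=\vartheta-a$, and $a=tb^+$ at $\tau=0$. Write $a=a_+b^++a_-b^-$. As long as $|a|\le4\ve$, \eqref{track} gives
\[
|a_+'-\sqrt5\,a_+|\le\ve,\qquad|a_-'+\sqrt5\,a_-|\le\ve .
\]
So $|a_-|\le\ve$ until $|a_+|$ reaches $3\ve$. Moreover, $|a_+|$ increases at a definite rate while it lies in $[\ve,3\ve]$.

Let $I_+$ be the set of $t\in[-\ve,\ve]$ for which $a_+$ first leaves $(-2\ve,2\ve)$ through the upper end, and $I_-$ the corresponding set for the lower end. These sets are disjoint, and $\pm\ve\in I_\pm$. They are relatively open, because the exit is transversal and, by Lemma~\ref{unique}, $a$ depends continuously on $t$, locally uniformly in $\tau$. Hence some $t$ belongs to neither. For this $t$, $|a_+|\le\ve$ for all $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{five}]
Fix $t$ as in Lemma~\ref{shoot}, and let $\gamma$ be the upper boundary of $N_j(\delta)$. We claim that $H_\gamma+f>0$ on its graph. By Lemma~\ref{star}, we have $M_j\ge c\delta-C\ve\ge c\delta/2$ there.

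Within distance $r_0$ of the central sphere, the claim follows from \eqref{center}, Lemma~\ref{shoot} and $H_\gamma=O(d^{-s})$. Where $d\ge r_0$, it follows from \eqref{expansion}. Within distance $r_0$ of the outer sphere, the planar graph is part of a line through $p_j$. Let $q$ be $+1$ above this line and $-1$ below it. For $|\bar z-\bar x|<1/10$ we have $v(x)\bar\sigma(\bar x,\bar z)\ge q(\bar z)$, since no part of the support lies above the line there. In the product picture, the principal value of $\int qK$ over this region is zero. Therefore $H_\gamma+f\ge c_sM_j/s-C>0$, and the claim holds.

By Lemma~\ref{monotone}, $H_\gamma+f>0$ also above the graph, within $N_j(3\kappa)$. The reverse inequality holds at and below the lower boundary. By \eqref{barrier}, truncating a set in $\mathcal K_j(3\kappa)$ to one in $\mathcal K_j(\delta)$ does not increase $\Gc_j$. So $E_j$ minimizes $\Gc_j$ in $\mathcal K_j(3\kappa)$. Let $h$ be as in Lemma~\ref{schur}, for the graphs bounding the $E_j$. By \eqref{sum} and Lemma~\ref{graph},
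\begin{equation}\label{coercive}
\Fc(D)\ge\frac cs\int_Dh\,d^{-1-s}
\end{equation}
for all $D\subset N(3\kappa)$.

Now let $D$ be any bounded set. Take $\beta:\R^n\setminus\Gamma\to[0,1]$ equal to $1$ on $N(2\kappa)$ and $0$ outside $N(3\kappa)$, with $|\nabla\beta|\le C/d$. Among the pairs with $\psi>0$, those with $\sigma=-1$ have $\beta=1$ at both points, and those with $\beta(x)\ne\beta(z)$ lie outside $N(\kappa)$. Since
\[
|\beta\chi_D(x)-\beta\chi_D(z)|\le|\chi_D(x)-\chi_D(z)|+\chi_D(x)\chi_D(z)|\beta(x)-\beta(z)|,
\]
it follows that
\[
\Fc(D)\ge\int_0^1\Fc(D\cap\{\beta>\mu\})\,d\mu+\int_D(1-\beta)m-C\int_{D\setminus N(\kappa)}d^{-s}.
\]
Outside $N(\kappa)$, $h$ is comparable to $d$. So \eqref{outside} shows that \eqref{coercive} holds for all bounded $D$, with a smaller $c$.

If $D\subset\{|x_n|\le1\}$ has positive measure, \eqref{split} and Lemma~\ref{schur} now give $\Delta_\sigma(D)>0$. The support of $\sigma$ lies in this slab, so Lemma~\ref{half} extends the inequality to all bounded $D$ of positive measure. Thus $\sigma$ is the unique solution of the Plateau problem.

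Its support lies in the closures of the five lenses $N_j(\delta)$. It meets every vertical segment across each of them, since $v$ has opposite signs at the two ends. Hence no point of the central sphere is regular.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} W. K. Allard, On the first variation of a varifold: boundary behavior, \emph{Ann. of Math.}, \textbf{101} (1975), 418--446.

\bibitem{ADM} L. Ambrosio, G. De Philippis and L. Martinazzi, Gamma-convergence of nonlocal perimeter functionals, \emph{Manuscripta Math.}, \textbf{134} (2011), 377--403.

\bibitem{BFV} B. Barrios, A. Figalli and E. Valdinoci, Bootstrap regularity for integro-differential operators and its application to nonlocal minimal surfaces, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.}, \textbf{13} (2014), 609--639.

\bibitem{Br} K. A. Brakke, Soap films and covering spaces, \emph{J. Geom. Anal.}, \textbf{5} (1995), 445--514.

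\bibitem{Ca} X. Cabr\'e, Calibrations and null-Lagrangians for nonlocal perimeters and an application to the viscosity theory, \emph{Ann. Mat. Pura Appl.}, \textbf{199} (2020), 1979--1995.

\bibitem{CRS} L. Caffarelli, J.-M. Roquejoffre and O. Savin, Nonlocal minimal surfaces, \emph{Comm. Pure Appl. Math.}, \textbf{63} (2010), 1111--1144.

\bibitem{CV} L. Caffarelli and E. Valdinoci, Regularity properties of nonlocal minimal surfaces via limiting arguments, \emph{Adv. Math.}, \textbf{248} (2013), 843--871.

\bibitem{CG} M. C. Caputo and N. Guillen, Regularity for non-local almost minimal boundaries and applications, preprint, arXiv:1003.2470.

\bibitem{DSV} S. Dipierro, O. Savin and E. Valdinoci, Boundary behavior of nonlocal minimal surfaces, \emph{J. Funct. Anal.}, \textbf{272} (2017), 1791--1851.

\bibitem{DSVV} S. Dipierro, O. Savin, E. Valdinoci and R. Villa, Regularity theory for non-local almost minimal surfaces via Euler--Lagrange inequalities at small scales, preprint, arXiv:2610.38940.

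\bibitem{F2M3} A. Figalli, N. Fusco, F. Maggi, V. Millot and M. Morini, Isoperimetry and stability properties of balls with respect to nonlocal energies, \emph{Comm. Math. Phys.}, \textbf{336} (2015), 441--507.

\bibitem{GL} M. A. M. Guaraco and S. Lynch, Plateau's problem via the Allen--Cahn functional, arXiv:2305.00363.

\bibitem{HS} R. Hardt and L. Simon, Boundary regularity and embedded solutions for the oriented Plateau problem, \emph{Ann. of Math.}, \textbf{110} (1979), 439--486.

\bibitem{Ma} W. S. Massey, Proof of a conjecture of Whitney, \emph{Pacific J. Math.}, \textbf{31} (1969), 143--156.

\bibitem{On} F. Onoue, On the shape of hypersurfaces with boundary which have zero fractional mean curvature, arXiv:2310.11567.

\bibitem{Pa} G. Palatucci, A singular Lawson cone minimizing the fractional perimeter in dimension seven, preprint, arXiv:2611.33496.

\bibitem{PPS} R. Paroni, P. Podio-Guidugli and B. Seguin, On the nonlocal curvatures of surfaces with or without boundary, \emph{Commun. Pure Appl. Anal.}, \textbf{17} (2018), 709--727.

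\bibitem{SV} O. Savin and E. Valdinoci, Regularity of nonlocal minimal cones in dimension 2, \emph{Calc. Var. Partial Differential Equations}, \textbf{48} (2013), 33--39.

\bibitem{Si} L. Silvestre, H\"older estimates for solutions of integro-differential equations like the fractional Laplace, \emph{Indiana Univ. Math. J.}, \textbf{55} (2006), 1155--1174.

\bibitem{Th} J. Thompson, Stable, $s$-minimal cones in $\mathbb R^3$ are flat, preprint, arXiv:2612.44703.

\bibitem{Wh} B. White, Stratification of minimal surfaces, mean curvature flows, and harmonic maps, \emph{J. Reine Angew. Math.}, \textbf{488} (1997), 1--35.

\end{thebibliography}
\end{document}
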